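# The most and least visited sites of two-dimensional random walk at multiples of the cover time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abe, Biskup and Lee found the scaling limit of the λ-thick and λ-thin points, λ<1, of discrete-time random walk in wired planar domains. We treat the critical value λ=1, both in wired domains and on the torus. The most visited sites converge to an explicit Poisson cluster process, and so do the least visited sites after the cover time. The intensity is the critical Gaussian multiplicative chaos of the walk's own macroscopic occupation field. In particular, the extreme local times have randomly shifted Gumbel limits.

## 1. Introduction

### 1.1 Setting

Put
$$L=\log N,\qquad g=\frac1{2\pi},\qquad \alpha=\frac2{\sqrt g},\qquad m_N=2\sqrt g\,L-\tfrac34\sqrt g\log L .$$
Let $X$ be discrete-time simple random walk on one of the following graphs $V_N$.

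**(W) Wired domains.** Let $D\subset\mathbb R^2$ be bounded and open with finitely many components. Assume that $\partial D$ has finitely many components, each of positive diameter. Let $\Lambda_N\subset\{x\in\mathbb Z^2:\operatorname{dist}_\infty(x/N,D^c)>1/N\}$ contain $\{x:\operatorname{dist}_\infty(x/N,D^c)>\delta\}$ for each $\delta>0$ and all large $N$. Set $V_N=\Lambda_N\cup\{o\}$, where every edge leaving $\Lambda_N$ ends at $o$. The starting vertex is arbitrary and may depend on $N$. This is the setting of [ABL].

**(T) The torus.** Here $V_N=\Lambda_N=(\mathbb Z/N\mathbb Z)^2$, $D=\mathbb R^2/\mathbb Z^2$, and the walk starts at $o=0$.

Write
$$d=\sum_{x\in V_N}\deg x\asymp N^2,\qquad \langle f\rangle=\frac1d\sum_{x\in V_N}f(x)\deg x,\qquad \ell_j(x)=\frac{\#\{0\le i<j:X_i=x\}}{\deg x}.$$
We observe the walk after a deterministic number $n=n_N$ of steps. With $t=n/d$ and $r=\sqrt{2t}$, assume
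$$\frac{t}{2gL^2}\to\theta\in(0,\infty],\qquad q:=\sqrt\theta .$$
The cover time corresponds to $\theta=1$. Fix a sign $\sigma$. The choice $\sigma=+1$ describes maxima, and $\sigma=-1$ describes minima, **for which we assume $\theta>1$**. Set $\rho=r+\sigma m_N$. Then $\rho\asymp r\ge cL$ and
$$\frac{gL}{r}\to\frac1{\alpha q},\qquad \frac{gL}{\rho}\to\frac1{\alpha(q+\sigma)}.\tag{1}$$

For a function $\ell$ on $V_N$, define
$$\Psi[\ell](x)=\sigma\,\frac{\ell(x)-\rho^2/2}{\rho}\quad(x\in\Lambda_N),\qquad Y[\ell](f)=\frac{\langle f\cdot(\ell-\langle\ell\rangle)\rangle}{r}.$$
Here $f\in C_c^\infty(D)$ is evaluated at $x/N$, with $f(o)=0$ in case (W). Fix $R_N\to\infty$ with $R_N=o(N)$. The process of local maxima of a field $\Psi$ is
$$\eta[\Psi]=\sum_{x\in\Lambda_N}\mathbf 1\Big\{\Psi(x)=\max_{y\in\Lambda_N,\,|y-x|\le R_N}\Psi(y)\Big\}\,\delta_{(x/N,\ \Psi(x),\ \Psi(x)-\Psi(x+\cdot))}.$$
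The last coordinate lies in $\mathbb R^{\mathbb Z^2}$ with the product topology. Its entries at sites outside $\Lambda_N$ may be chosen arbitrarily.

### 1.2 Previous results

In case (W), Abe, Biskup and Lee [ABL], building on Abe and Biskup [AB1], consider levels $a_N\sim2g(\sqrt\theta+\sigma\lambda)^2L^2$ with $0<\lambda<1$ (and $\lambda<\sqrt\theta$ for thin points). They prove that the normalized point measure of $(x/N,(\ell_n(x)-a_N)/\sqrt{2a_N})$ converges, with a subcritical chaos as its spatial part. They exclude $\lambda=1$ and leave the torus to later work. Our level $a_N=\rho^2/2$ has $\lambda=1$.

For the extreme values at these times, the best results I know give the leading order,
$$L^{-2}\max\ell_n\to2g(\sqrt\theta+1)^2,\qquad L^{-2}\min\ell_n\to2g(\sqrt\theta-1)_+^2 .$$
These are due to Abe [A1] on the torus and to [AB1, ABL] in wired domains.

Limit laws for the maximal local time are known on trees [A2, AB2], and Rosen [R] proved tightness for a Brownian problem corresponding to $\theta=0$. The limit law of the cover time was recently obtained by Louidor and Saglietti [LS] in case (W) and by Zhou [Z] in case (T). Those two theorems concern the last zeros of $\ell_n$ at $\theta=1$.

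### 1.3 The new result

In case (W), let $\mathbf H$ be the Dirichlet Gaussian free field in $D$, with covariance $(-\Delta)^{-1}$, minus its average over $D$. In case (T), let $\mathbf H$ be the zero-average free field. Its critical chaos is the limit in probability
$$Z(\mathbf H)(dx)=c_0\lim_{\varepsilon\downarrow0}\sqrt{\log(1/\varepsilon)}\;\varepsilon^2e^{\alpha\mathbf H_\varepsilon(x)}dx,\tag{2}$$
where $\mathbf H_\varepsilon$ is the circle average. On the torus we take this limit in the open square $(0,1)^2$ and give the complement no mass. The universal constant $c_0$ is fixed in Section 3.

Let $\omega$ have the Biskup–Louidor cluster law $\nu$ of the discrete free field, also recalled in Section 3. Let $(\gamma_e)$ be independent standard Gaussians on the edges of $\mathbb Z^2$, independent of $\omega$. Define
$$W(z)=-\frac12\omega(z)-\frac18\sum_{z'\sim z}\omega(z')+\frac18\sum_{e\ni z}\gamma_e .$$
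We will show that $W$ has a unique maximizer $z_*$ and that $C_*:=Ee^{\alpha W(z_*)}$ is finite. Put
$$\nu_*(A)=C_*^{-1}E\big[e^{\alpha W(z_*)};\,W(z_*)-W(z_*+\cdot)\in A\big],\qquad c_\sigma=\sqrt{\frac{q}{q+\sigma}},$$
with $c_\sigma=1$ when $\theta=\infty$.

**Theorem 1.** *In both geometries,*
$$\big(Y[\ell_n],\ \eta[\Psi[\ell_n]]\big)\ \Longrightarrow\ \big(\mathbf H/\operatorname{Leb}(D),\ \eta\big),$$
*where, given $\mathbf H$, the process $\eta$ is Poisson with intensity*
$$c_\sigma C_*\,Z(\sigma\mathbf H)(dx)\otimes e^{-\alpha u}du\otimes\nu_*.\tag{3}$$
*The first component converges in finite-dimensional distributions. The second is tested against bounded continuous functions that vanish for heights below some level.*

**Corollary 2.** *With probability tending to one, $\sigma\ell_n$ has a unique maximizer $x^*$ in $\Lambda_N$. The pair*
$$\Big(x^*/N,\ \ \sigma\big(\sqrt{2\ell_n(x^*)}-\sqrt{2t}\big)-m_N\Big)$$
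*converges in law. With $Z=Z(\mathbf H)$, the limit gives $A\times(-\infty,u]$ the mass*
$$E\Big[\frac{Z(A)}{Z(D)}\exp\big(-\alpha^{-1}c_\sigma C_*Z(D)e^{-\alpha u}\big)\Big].$$

For example, let $K_n^*$ be the largest number of visits to a site of the torus, and let $n\sim\frac4\pi\theta N^2L^2$. Then
$$P\Big(\sqrt{K_n^*}\le\frac{\sqrt n}N+\frac{2\log N}{\sqrt\pi}-\frac{3\log\log N}{4\sqrt\pi}+u\Big)\to E\exp\big(-\alpha^{-1}c_+C_*Z(D)e^{-2\sqrt\pi u}\big).$$

Thus Theorem 1 extends the thick-point, thin-point and local-structure theorems of [ABL] to the extremal level. It also covers the torus with deterministic centering, allows arbitrarily long times, and identifies the random intensity as a function of the limiting occupation field. It does not cover $\theta=0$, minima at $\theta=1$, or levels whose depth below the extremum diverges with $N$.

### 1.4 Method

A discrete Ray–Knight identity shows that the local time of a random loop, plus an independent field, is a noisy local function of the free field. We find the extremes of this sum. We then remove the independent field by inverting a convolution of factorial moment measures, treating the length of the loop as one more coordinate. Finally we pass from loops to a fixed time.

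Deconvolving the Ray–Knight identity is the idea of [AB1, ABL]. The link between edge crossings and random currents comes from Werner [W]; see also Lupu, Sabot and Tarrès [LST]. Averaging over the observation time on the torus, and inverting the resulting Gamma convolution, also appears in Zhou's work [Z] on the cover time.

## 2. Preliminaries

Constants do not depend on $N$, which is always large. We use probabilistic language for sequences of measures with bounded total mass.

### 2.1 Green function estimates

Let $h$ be the discrete free field with $h(o)=0$. Its covariance $G_o(x,y)$ is the expected local time at $y$, starting from $x$, before hitting $o$. Let $G$ be the covariance of $H=h-\langle h\rangle$. In case (W), set $|o-y|=N$ for every $y\in V_N$. Standard estimates ([LL]; see also [ABL, §3]) give
$$-C\le G(x,y)\le g\log\frac N{1+|x-y|}+C,\qquad \operatorname{Var}(H(x)-H(y))\le1\quad(x\sim y).\tag{4}$$
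They also give $G(x,x)=gL+O(1)$ for $x/N$ in compact subsets of $D$. In case (W) these follow from the corresponding estimates for $G_o$, because $\langle G_o(x,\cdot)\rangle\le C$.

Fix $C_0$ with $G^+:=G+C_0\ge0$. If $P$ is the transition matrix, then $(I-P)G(\cdot,y)=\mathbf 1_y/\deg y-1/d$. Hence
$$E^x\ell_j(y)=j/d+G(x,y)-E^xG(X_j,y)\le j/d+G^+(x,y).\tag{5}$$

Let $p_j(x,y)=P^x(X_j=y)/\deg y$. By reversibility, $p_{2i}(x,x)$ is nonincreasing in $i$, and $p_j(x,y)\le\max_zp_{2\lfloor j/2\rfloor}(z,z)$. So (5) gives $p_j\le C(1/d+L/j)$. Since $\langle G^+(\cdot,y)\rangle=C_0$, we obtain
$$E^xG^+(X_j,y)\le C\sqrt L=o(r)\qquad\text{for }j\ge j_N:=\lceil d\sqrt L\rceil.\tag{6}$$

Ordering the visit times and using (5) gives $E^x\ell_j(y)^k\le k!\,(j/d+gL+C)^k$. Call an exponent $\beta$ *admissible* if $\beta>\alpha$ when $\sigma=+1$, and if $\beta>0$ when $\sigma=-1$. By (1), there are $\varepsilon_0>0$ and an admissible $\beta$ such that
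$$P^x(\ell_j(y)\ge a\rho)\le Ce^{-\beta a}\qquad(a\ge0,\ j\le2\varepsilon_0rd).\tag{7}$$

### 2.2 Convergence of extremes

For a sequence of random fields $\Psi=\Psi_N$ on $\Lambda_N$, write
$$\Gamma(u)=\{x:\Psi(x)\ge-u\},\qquad S_b(\Psi)=\sum_xe^{b\Psi(x)}.$$
Call $\Psi$ **tame** if $S_b(\Psi)$ is tight for every $b>\alpha$. Then $|\Gamma(u)|$ is tight for each $u$.

A tame sequence **converges to $(x_i,F_i)_{i\ge1}$** if there are random sites $x_i^N$, called *roots*, with two properties:

* $(x_i^N/N,\Psi(x_i^N+\cdot))_i\Rightarrow(x_i,F_i)_i$ in the product topology, where the $x_i$ are distinct points of $D$.
* For each $u$,
$$\lim_{k\to\infty}\limsup_{N\to\infty}P\Big(\Gamma(u)\not\subset\bigcup_{i\le k}B(x_i^N,k)\Big)=0.\tag{8}$$

Fatou's lemma then gives $\sum_{i,z}e^{bF_i(z)}<\infty$. Let $z_i$ be the lexicographically first maximizer of $F_i$. The *limit process* is
$$\eta=\sum_i\delta_{(x_i,\ F_i(z_i),\ F_i(z_i)-F_i(z_i+\cdot))}.$$

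A tame sequence is **regular** if the following hold for all $u$, all $k$, and all deterministic vertices $z_N$.

* **(R1)** With probability tending to one as $N\to\infty$ and then $\delta\downarrow0$, the points of $\Gamma(u)$ are at distance at least $\delta N$ from $z_N$ and, in case (W), from $N\partial D$, and their mutual distances avoid $[1/\delta,\delta N]$.
* **(R2)** With probability tending to one as $N\to\infty$ and then $u'\to\infty$, the set $\Gamma(u')$ contains the $k$-neighbourhood of $\Gamma(u)$, and contains $k$ points at mutual distances greater than $2\sqrt N$.

Two sequences $\Psi,\Psi'$ are **comparable** if $\max_{\Gamma(u)\cup\Gamma'(u)}|\Psi-\Psi'|$ is tight for each $u$. They are **close** if this maximum tends to zero in probability.

**Lemma 3.** *Let $\Psi,\Psi'$ be tame. The following statements hold, also jointly with auxiliary variables.*

*(a) If $\Psi$ converges, the law of $\eta$ does not depend on the roots. If moreover each $F_i$ has a unique maximizer, then $\eta[\Psi]\Rightarrow\eta$.*

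*(b) If $\Psi$ converges and $P(x_i=x)=0$ for all $i,x$, then $\Psi$ is regular. A regular sequence has a convergent subsequence whose roots are functions of $\Psi$.*

*(c) Regularity, and property (8) for given roots, pass to comparable sequences. Close sequences have the same limits.*

*Proof.* (a) Let $f(x,F)$ be bounded and continuous, and vanish when $F(0)$ is below some level. By (8),
$$\sum_xf(x/N,\Psi(x+\cdot))\Rightarrow\sum_{i,z}f(x_i,F_i(z+\cdot)).\tag{9}$$
The point process on the right determines $\eta$: keep the atoms whose first maximizer is the origin. Conversely, $\eta$ determines it.

For the second claim, fix $k$. With high probability, an $R_N$-ball centred in one of the first $k$ balls $B(x_i^N,k)$ contains that ball and misses the others. So by (8) the high local maxima are the maximizers in these balls.

(b) The first claim follows from the definitions, after passing to a subsequence along which $z_N/N$ converges.

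For the second, let $x_i^N$ maximize $\Psi$ among sites at distance greater than $\sqrt N$ from the earlier roots, breaking ties deterministically. Tameness and (R2) make the profiles tight. By (R1), their limiting locations are distinct and lie in $D$. If $|\Gamma(u)|\le k$, every point of $\Gamma(u)$ is within $\sqrt N$ of one of the first $k$ roots that lies in $\Gamma(u)$. So (R1) gives (8).

(c) For comparable sequences, each level set of one lies, with probability arbitrarily close to one, in a lower level set of the other. This transfers (R1), (R2) and (8). Close sequences also have the same limiting profiles at the roots. ∎

**Lemma 4.** *Let $\ell$ be measurable for a $\sigma$-field $\mathcal F$, and let $\kappa\ge0$. Suppose that for some admissible $\beta$ there are events $\mathcal E$, of asymptotic probability arbitrarily close to one, such that*
$$P(\mathcal E,\ \kappa(x)>a\rho\mid\mathcal F)\le C_{\mathcal E}\,e^{-\beta a}\qquad(x\in\Lambda_N,\ a\ge0).$$
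*If one of $\Psi=\Psi[\ell]$ and $\Psi'=\Psi[\ell+\kappa]$ is tame, then both are, and they are comparable.*

*Proof.* We have $\Psi'=\Psi+\sigma\kappa/\rho$. All expectations below are restricted to $\mathcal E$.

Let $\sigma=+1$. It suffices to consider $b\in(\alpha,\beta)$, since $S_b^{1/b}$ decreases in $b$. We have $S_b(\Psi)\le S_b(\Psi')$ and $E[S_b(\Psi')\mid\mathcal F]\le CS_b(\Psi)$. Moreover,
$$E\big[\#\{x\in\Gamma'(u):\kappa(x)>K\rho\}\mid\mathcal F\big]\le Ce^{bu-(\beta-b)K}S_b(\Psi).$$
These bounds give both claims.

Let $\sigma=-1$. By Jensen's inequality,
$$0\le\log\frac{S_b(\Psi)}{S_b(\Psi')}\le b\sum_x\frac{e^{b\Psi(x)}}{S_b(\Psi)}\,\frac{\kappa(x)}\rho,$$
and the right side has bounded expectation. Comparability follows from a union bound over the $\mathcal F$-measurable set $\Gamma(u)\supset\Gamma'(u)$. ∎

## 3. The Gaussian input

We use the following published results for the field $h$ in case (W), rescaled to our normalization.

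* **[BL1, Theorem 2.1].** The process $\eta[h-m_N]$ converges to a Cox process $\{(x_i,u_i,\omega_i)\}$ with intensity $Z^D(dx)\otimes e^{-\alpha u}du\otimes\nu$. The law $\nu$ on $[0,\infty)^{\mathbb Z^2}$ does not depend on $D$.
* **[BL1, Theorem 2.6].** For $b>\alpha$, the sum $S_b(h-m_N)$ converges in law to the finite variable $\sum_{i,z}e^{b(u_i-\omega_i(z))}$. (It is written there as a mixture of stable laws.)
* **[BL2, Theorems 2.1 and 2.9]; see [BGL, §2].** The measure $Z^D$ is almost surely finite, nonzero and nonatomic. It has the law of $Z(\mathbf h)$, defined by (2) for the Dirichlet field $\mathbf h$, with a universal constant $c_0$. This fixes $c_0$.

By (2), $Z(\mathbf h+\psi)=e^{\alpha\psi}Z(\mathbf h)$ for continuous $\psi$.

**Proposition 5.** *In both geometries, $\sigma H-m_N$ is tame. Jointly with $\langle fH\rangle\Rightarrow\mathbf H(f)/\operatorname{Leb}(D)$, it converges to $(x_i,u_i-\omega_i)_i$. Given $\mathbf H$, the triples $(x_i,u_i,\omega_i)$ are Poisson with intensity $Z(\sigma\mathbf H)\otimes e^{-\alpha u}du\otimes\nu$.*

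*Proof.* By symmetry take $\sigma=+1$.

*Case (W).* The first cited result supplies roots for $h-m_N$, and the second gives tameness. The part of $S_b$ coming from $\bigcup_{i\le k}B(x_i^N,k)$ is at most $S_b$, and it has the same limit law as $N\to\infty$ and then $k\to\infty$. So the difference tends to zero in probability, which proves (8).

Joint convergence with $\mathbf h$ follows by a Cameron–Martin argument, as in [BGL]. Tilt the law of $h$ by $\exp(N^{-2}\sum_xf(x/N)h(x))$. This adds a bounded deterministic function, which converges locally uniformly to $\psi=(-\Delta)^{-1}f$. The limiting intensity therefore becomes $e^{\alpha\psi}Z(\mathbf h)=Z(\mathbf h+\psi)$.

It follows that, in any joint subsequential limit and for bounded $\Phi$, the expectations $E[e^{\mathbf h(f)}\Phi(\eta)]$ are those of a process that is Poisson given $\mathbf h$, with spatial intensity $Z(\mathbf h)$. They determine the joint law. Finally subtract $\langle h\rangle$. It converges jointly to the average of $\mathbf h$, by convergence of the Green function and $\deg o=o(d)$ [ABL, §3 and Lemma 5.8].

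*Case (T).* Let $S=(0,1)^2$. The Markov property gives $H=h^S+B_N$. Here $h^S$ is the Dirichlet field in $\{2,\dots,N-2\}^2$, the function $B_N$ is harmonic there, and $B_N+\langle h^S\rangle$ is independent of $h^S$.

On compact subsets of $S$, both $H(x)$ and $h^S(x)-\langle h^S\rangle$ have variance $gL+O(1)$. Hence $B_N$ has locally bounded variance. By interior estimates for harmonic functions, it is tight for locally uniform convergence.

In any joint limit, $\mathbf H=\mathbf h^S+B$ on $S$, with $B$ continuous. By case (W) and independence, the profiles of $H-m_N$ at the roots of $h^S$ have the asserted limit, with spatial intensity $e^{\alpha B}Z(\mathbf h^S)=Z(\mathbf H)$. Tameness and (8) hold for the restriction to $NK$, for each compact square $K\subset S$.

Finitely many translates of $K$ cover the torus, so translation invariance gives tameness everywhere. It also shows that the expected proportion of $S_b(H-m_N)$ coming from outside $NK$ is $1-\operatorname{Leb}(K)+o(1)$. Letting $K\uparrow S$ proves (8). Tameness forces $Z(\mathbf H)$ to be finite. ∎

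## 4. A discrete Ray–Knight coupling

For $s\ge0$, let $\ell^{(s)}$ be the local time of a loop formed by concatenating a $\mathrm{Poisson}(s\deg o)$ number of independent excursions from $o$.

Let $\varphi=\sqrt{2s}+h$, and put $J_e=|\varphi(x)\varphi(y)|$ for each edge $e=xy$. Given $\varphi$, let $(\mathsf n_e)$ be independent $\mathrm{Poisson}(J_e)$ variables, conditioned on $\sum_{e\ni x}\mathsf n_e$ being even at every vertex. Define
$$\kappa_s(x)=\frac1{2\deg x}\sum_{e\ni x}\mathsf n_e .$$

**Lemma 6.** *If $\ell^{(s)}$ and $\kappa_0$ are independent, then $\ell^{(s)}+\kappa_0$ has the law of $\kappa_s$ on $V_N$.*

*Proof.* Let $U=V_N\setminus\{o\}$ and $K^s_x=\kappa_s(x)\deg x$. Up to a constant independent of $s$, the density of $\varphi|_U$ is
$$\exp\Big(-\tfrac12\sum_{x\in V_N}\varphi(x)^2\deg x+\sum_{e=xy}\varphi(x)\varphi(y)\Big).$$
Expand the edge factors and sum over the signs of $\varphi|_U$. This shows that $(|\varphi|,\mathsf n)$ has joint density proportional to
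$$\prod_e\frac1{\mathsf n_e!}\prod_{x\in V_N}|\varphi(x)|^{2K_x^s}e^{-\varphi(x)^2\deg x/2}.\tag{10}$$
Given $K^s$, the variables $\varphi(x)^2\deg x/2$, $x\in U$, are therefore independent $\mathrm{Gamma}(K_x^s+\frac12)$.

Give the loop independent exponential holding times, and let $\mathcal L$ be its continuous local time, normalized by degree. Given the visit counts $K'$, the variables $\mathcal L(x)\deg x$, $x\in U$, are independent $\mathrm{Gamma}(K'_x)$. The second Ray–Knight theorem [EKMRS] states that $\mathcal L+h^2/2$, with $h$ independent of $\mathcal L$, has the law of $\varphi^2/2$ on $U$. Taking Laplace transforms,
$$E\prod_{x\in U}(1+z_x)^{-K'_x-K^0_x-1/2}=E\prod_{x\in U}(1+z_x)^{-K^s_x-1/2}\qquad(z_x\ge0).$$
This proves the claim on $U$.

Now prescribe the values on $U$ and the value $k$ at $o$. For both $K'+K^0$ and $K^s$, the probability of this event is $e^{-s\deg o}s^k$ times a number independent of $s$; for $K^s$ use (10). The sums over $k$ agree for every $s$, so the coefficients agree. ∎

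Put $\zeta_e=\sqrt{\mathsf n_e}-\sqrt{J_e}$. Given $\varphi$ and all the parities, the $\mathsf n_e$ are independent Poisson variables, each conditioned on its own parity. Under this conditioning,
$$|E\mathsf n_e-J_e|\le C,\qquad \operatorname{Var}\mathsf n_e\le C(1+J_e),\qquad Ee^{\zeta_e^2/2}\le C,\qquad \zeta_e\Rightarrow\mathcal N(0,\tfrac14)\ \text{ as }J_e\to\infty.\tag{11}$$
Indeed, the mean is $J\tanh J$ or $J\coth J$. For $J\ge1$, each parity has probability at least $1/3$, and Chernoff's bound for the unconditioned law gives $P(|\zeta|\ge a)\le2e^{-a^2}$. For $J\le1$, the conditional probability of the value $j$ is at most $1/j!$. The last claim is the local central limit theorem.

For $x\in\Lambda_N$, the number $2\kappa_s(x)$ is the average of four $\mathsf n_e$. Let $\mathcal N_x$ consist of $x$ and its neighbours, and let $\zeta^*_x=\max_{e\ni x}|\zeta_e|$. Then
$$\min_{\mathcal N_x}|\varphi|-\zeta_x^*\le\sqrt{2\kappa_s(x)}\le\max_{\mathcal N_x}|\varphi|+\zeta_x^*.\tag{12}$$

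### The measure $\mathbf Q$

Give $s$ the measure $ds/r$ on $[t-rL^{3/4},\,t+rL^{3/4}]$. Given $s$, use Lemma 6 to couple three objects:

* the loop, with length $T$ and local time $\ell$;
* an independent field $h$, with its current and $\kappa=\kappa_0$;
* a field $\varphi$, with its current and $\tilde\ell=\kappa_s$, such that $\tilde\ell=\ell+\kappa$.

Call the resulting measure $\mathbf Q$. Its mass is $2L^{3/4}$. From now on write
$$H=\varphi-\langle\varphi\rangle,\qquad H'=h-\langle h\rangle,$$
$$v=\frac{\langle\ell\rangle-t}r=\frac{T-n}{rd},\qquad \tilde v=\frac{\langle\varphi\rangle^2-r^2}{2r},\qquad \xi_0^N=\frac{\langle h\rangle^2}{2r}.$$
Given $s$, both $H$ and $H'$ have covariance $G$. Since $\langle h\rangle=-H'(o)$, the variables $\xi_0^N$ are tight.

**Lemma 7.** *For each test function $f$, outside a set of vanishing $\mathbf Q$-measure,*
$$\tilde v=v+\xi_0^N+o(1),\qquad Y[\ell](f)=\langle fH\rangle+o(1).$$

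*Proof.* Let $f$ be bounded, with increments $O(1/N)$ across edges, and put $f_e=(f(x)+f(y))/2$. Then
$$\langle f\tilde\ell\rangle-\tfrac12\langle f\varphi^2\rangle=\frac1d\sum_{e=xy}\Big[f_e(\mathsf n_e-J_e)-\frac{f_e}2\big(|\varphi(x)|-|\varphi(y)|\big)^2-\frac{f(x)-f(y)}4\big(\varphi(x)^2-\varphi(y)^2\big)\Big].$$
By (4) and (11), its $L^2$ norm given $s$ is $O(1+r/N)$. The same holds for $\kappa$ and $h$.

The variables $\langle fH^2\rangle$ and $\langle fH'^2\rangle$ have equal means. Their variances are bounded, by Wick's formula and (4). Consequently
$$\langle f\ell\rangle=\tfrac12\langle f\rangle\big(\langle\varphi\rangle^2-\langle h\rangle^2\big)+\langle\varphi\rangle\langle fH\rangle-\langle h\rangle\langle fH'\rangle+\mathrm{Err},$$
where $\mathrm{Err}/r$ has $L^2$ norm $O(1/L)$ given $s$. Thus $\mathbf Q(|\mathrm{Err}|>rL^{-1/4})=O(L^{-3/4})$.

Taking $f=1$ gives the first claim. For the second, use $f-\langle f\rangle$. By Gaussian tail bounds, outside a set of vanishing measure we have $|\langle\varphi\rangle-r|+|\langle h\rangle|\le CL^{3/4}$ and $|\langle fH\rangle|+|\langle fH'\rangle|\le L^{1/8}$. Since $r\ge cL$, the claim follows. ∎

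For every $k$, we have $\int_0^\infty P(\mathrm{Poisson}(s\deg o)=k)\,ds=1/\deg o$. Therefore
$$\mathbf Q(\text{loop}\in\cdot)\le\frac1{r\deg o}\sum_{j\ge0}P^o\big(X[0,j]\in\cdot\,,\ X_j=o\big).\tag{13}$$
With (5), this gives $\mathbf Q(v\in[a,a+1])\le C$, uniformly in $a$. Now $\xi_0^N$ is tight and independent of $v$. So Lemma 7 yields, for every bounded interval $I$,
$$\lim_{K\to\infty}\limsup_{N\to\infty}\big[\mathbf Q(v\in I,|\tilde v|>K)+\mathbf Q(\tilde v\in I,|v|>K)\big]=0.\tag{14}$$

## 5. The extremes of $\tilde\ell$

For $c>0$, define a $\sigma$-finite law $\mathbf M_c$ of $(v,Y,\eta)$ as follows. The coordinate $v$ has Lebesgue measure, and $Y=\mathbf H/\operatorname{Leb}(D)$ is independent of it. Given both, $\eta$ is Poisson with intensity
$$c\,C_*e^{\sigma\alpha v}Z(\sigma\mathbf H)(dx)\otimes e^{-\alpha u}du\otimes\nu_*.$$
We record $Y$ on a countable dense family of test functions, which determines $Z(\sigma\mathbf H)$.

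**Proposition 8.** *For each bounded interval $I$, the field $\Psi[\tilde\ell]$ is regular and converges under $\mathbf Q(\cdot\,;\tilde v\in I)$. The joint limit of $\tilde v$, $Y[\ell]$ and the limit process is $\mathbf M_1$ restricted to $I$.*

*Proof.* **The law of $(\tilde v,H)$.** We have $\langle\varphi\rangle=\sqrt{2s}-H(o)$, and $H$ is independent of $s$. Discard the set $|H(o)|>L^{3/4}/2$, whose measure vanishes. For fixed $H$, the map $s\mapsto\tilde v$ then has derivative $(1+o(1))/r$, and its range contains $I$. So on $\{\tilde v\in I\}$ the law of $(\tilde v,H)$ is Lebesgue measure times the law of $H$, up to $o(1)$ in total variation. Also $\langle\varphi\rangle=r+\tilde v+o(1)$.

**Profiles.** Use the roots of Proposition 5. Near the $i$-th root, $\varphi-\rho$ converges to $\tilde v+\sigma(u_i-\omega_i)$. At such sites a Taylor expansion gives
$$\frac{\tilde\ell(x)-\rho^2/2}\rho=\frac14\sum_{e=xy}\Big(\frac{\varphi(x)+\varphi(y)}2-\rho+\zeta_e\Big)+o(1),$$
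where the sum is over the four edges at $x$. By (11), the profiles of $\Psi[\tilde\ell]$ converge to $\sigma\tilde v+u_i+W_i$, with $W_i$ independent copies of $W$.

**Tameness and (8).** By Proposition 5 we may assume $\max|H|\le m_N+K$. Define $\chi=\rho-\varphi$ if $\sigma=-1$, and $\chi=(\varphi^2-\rho^2)/(2\rho)$ if $\sigma=+1$. From (12), using $\rho^2-z^2\le2\rho(\rho-z)$ in the first case,
$$\Psi[\tilde\ell](x)\le\max_{\mathcal N_x}\chi+2\zeta_x^*+(\zeta_x^*)^2/(2\rho).$$
Hence, by (11),
$$E\big[e^{b\Psi[\tilde\ell](x)}\mid\varphi\big]\le C\sum_{y\in\mathcal N_x}e^{b\chi(y)}.\tag{15}$$
We claim that for each $b>\alpha$ there is $b_0>\alpha$ such that, simultaneously for all $A\subset V_N$,
$$\sum_{y\in A}e^{b\chi(y)}\deg y\le C\sum_{y\in A\cap\Lambda_N}e^{b_0(\sigma H(y)-m_N)}+o_P(1).\tag{16}$$

For $\sigma=-1$ we have $\chi=-H-m_N+O(1)$. In case (W) the vertex $o$ contributes $O_P(N^2e^{-bm_N})=o_P(1)$. This gives (16).

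For $\sigma=+1$, choose $\delta\in(0,1)$ with $b_0:=b(1-\delta)>\alpha$ and $\delta m_N\le2r$. If $H(y)\ge(1-\delta)m_N$, then
$$\chi(y)=(\varphi(y)-\rho)+\frac{(\varphi(y)-\rho)^2}{2\rho}\le(1-\delta)(H(y)-m_N)+O(1).$$
At every other vertex, $|\varphi(y)|\le r+a_y+O(1)$, where $a_y=\min\{|H(y)|,(1-\delta)m_N\}$. There
$$\chi(y)\le-(m_N-a_y)\frac{2r+m_N+a_y}{2(r+m_N)}+O(1)\le-\frac{m_N^2-a_y^2}{2m_N}+O(1).$$
By (4), $P(a_y\ge zm_N)\le N^{-2z^2+o(1)}$ uniformly for $z\in[0,1]$. Split the range of $a_y$ into unit intervals and use $\alpha m_N\sim4L$. The expected total contribution of these vertices is then at most
$$\max_{0\le z\le1-\delta}N^{-2(b/\alpha-1)(1-z^2)+o(1)}\to0.$$
This proves (16).

Now (15), (16) and Proposition 5 give tameness. For (8), take $A$ to be the complement of $\bigcup_{i\le k}B(x_i^N,k-1)$. For $b_1\in(\alpha,b_0)$, the sum on the right of (16) is at most
$$S_{b_1}(\sigma H-m_N)\,\exp\Big((b_0-b_1)\max_{A\cap\Lambda_N}(\sigma H-m_N)\Big).$$
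This tends to zero in probability as $N\to\infty$ and then $k\to\infty$.

**The limit process.** Tameness gives $\sum_{i,z}e^{b(u_i+W_i(z))}<\infty$. So $W$ attains its maximum. The maximizer is unique because, given $\omega$, the differences $W(z)-W(z')$ are nondegenerate Gaussians.

Only finitely many $i$ satisfy $u_i+\max W_i\ge0$. Their conditional mean number is $\alpha^{-1}C_*Z(\sigma\mathbf H)(D)$, and they form a Poisson process, so $C_*<\infty$. The Poisson mapping theorem and Lemma 7 now give $\mathbf M_1$. Regularity follows from Lemma 3(b). ∎

## 6. Removing the independent field

**Proposition 9.** *For each bounded interval $I$, the field $\Psi[\ell]$ is regular under $\mathbf Q(\cdot\,;v\in I)$. Every joint subsequential limit of $v$, $Y[\ell]$ and the limit process is $\mathbf M_{c_\sigma}$ restricted to $I$. In particular, $\mathbf Q(v\in I)\to|I|$.*

*Proof.* **Step 1: compactness.** By (14), $\Psi[\tilde\ell]$ is also regular under $\mathbf Q(\cdot\,;v\in I)$. Under this measure, $(h,\kappa)$ has its original law and is independent of the loop.

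On $\mathcal E=\{\langle h\rangle^2\le KL\}$, inequality (12) gives
$$\kappa(x)\le\frac{1+\delta}2\max_{\mathcal N_x}H'^2+C_\delta\big(KL+(\zeta_x^*)^2\big).$$
By (1), (4) and (11), $E[e^{\beta\kappa(x)/\rho};\mathcal E]$ is bounded whenever $\beta(1+\delta)<\alpha(q+\sigma)$. This allows an admissible $\beta$. By Lemmas 4 and 3(c), $\Psi[\ell]$ is regular and comparable with $\Psi[\tilde\ell]$.

Take roots that are functions of $\ell$, as in Lemma 3(b). Along a diagonal subsequence, $(v,Y[\ell],\Psi[\ell])$ converges, vaguely in $v$. Call the limit $(v,Y,(x_i,F_i)_i)$, and call its $\sigma$-finite law $\mathbf M$.

**Step 2: the effect of $\kappa$.** The roots are independent of $h$. By (R1), they are macroscopically separated from each other, from $o$, and from the boundary. Put $\iota=0$ in case (W) and $\iota=1$ in case (T). Since $h=H'-H'(o)$, the covariance estimates of §2.1 give
$$(gL)^{-1/2}\big(\langle h\rangle,\ (h(x_i^N))_{i\ge1}\big)\Rightarrow\big(\iota g_0,\ (\iota g_0+g_i)_{i\ge1}\big),$$
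where $g_0,g_1,\dots$ are independent standard Gaussians, independent of the limit in Step 1.

For fixed $z$, (4) and (12) give $\sqrt{2\kappa(x_i^N+z)}=|h(x_i^N)|+O_P(1)$. So, by (1),
$$\xi_0^N\Rightarrow\xi_0=\frac{\iota g_0^2}{2\alpha q},\qquad \frac{\kappa(x_i^N+z)}\rho\Rightarrow\xi_i=\frac{(\iota g_0+g_i)^2}{2\alpha(q+\sigma)}.$$
All these variables vanish when $q=\infty$.

By Lemma 3(c), $\Psi[\tilde\ell]$ converges with the same roots to $(x_i,F_i+\sigma\xi_i)_i$. Combining Lemma 7, (14), Lemma 3(a) and Proposition 8 gives the following statement.

> Starting from $\mathbf M$, replace $v$ by $v+\xi_0$ and the height $u_i$ of the $i$-th atom of $\eta$ by $u_i+\sigma\xi_i$. The resulting law is $\mathbf M_1$.

**Step 3: deconvolution.** Fix $k\ge0$ and a Borel set $A$ of $k$-tuples of marks, where a mark is a location together with a shape. Fix a Borel set $B$ of values of $Y$; if $k\ge1$, assume that $Z(\sigma\mathbf H)(D)$ is bounded on $B$. Define a measure $\mu$ on $\mathbb R^{k+1}$ by
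$$\mu(f)=\int d\mathbf M\ \mathbf 1_B(Y)\sum_{i_1,\dots,i_k\ \text{distinct}}\mathbf 1_A(\text{marks of }i_1,\dots,i_k)\,f(v,\sigma u_{i_1},\dots,\sigma u_{i_k}).$$
Define $\tilde\mu$ in the same way from $\mathbf M_1$, and let $\Pi$ be the law of $(\xi_0,\dots,\xi_k)$. Step 2 and exchangeability give $\mu*\Pi=\tilde\mu$.

By the Poisson moment formula, the density of $\tilde\mu$ at $(v,y_1,\dots,y_k)$ is a finite constant times $\exp\big(\sigma\alpha\sum_{j=1}^k(v-y_j)\big)$.

For $a<1$ and $z\in\mathbb R$,
$$Ee^{a(g_1+z)^2/2}=(1-a)^{-1/2}e^{az^2/(2(1-a))}.$$
Take $a=\sigma/(q+\sigma)$, so that $1-a=c_\sigma^2$ and $a/(1-a)=\sigma/q$. This gives
$$E\big[e^{\sigma\alpha(\xi_j-\xi_0)}\mid g_0\big]=c_\sigma^{-1}\qquad(j\ge1).$$
The dependence on $g_0$ cancels, which is why both geometries have the same constant. It follows that $\tilde\mu*\Pi=c_\sigma^{-k}\tilde\mu$, and hence
$$\mu*\Pi*\Pi=(c_\sigma^k\tilde\mu)*\Pi*\Pi.\tag{17}$$
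Both sides are locally finite.

The $\xi_j$ are the squares of the coordinates of a centred Gaussian vector, with some covariance $\Sigma$. So $\Pi*\Pi$ has characteristic function $1/\det(I-2i\Sigma\operatorname{diag}p)$, the reciprocal of a polynomial. For $f\in C_c^\infty(\mathbb R^{k+1})$, put
$$f_1=\det\big(I-2\Sigma\operatorname{diag}(\partial_0,\dots,\partial_k)\big)f\in C_c^\infty(\mathbb R^{k+1}).$$
Fourier inversion gives $\int f_1(y+z)\,(\Pi*\Pi)(dz)=f(y)$. Integrate $f_1$ against (17); local finiteness justifies Fubini's theorem. We obtain $\mu=c_\sigma^k\tilde\mu$.

The case $k=0$ identifies the law of $(v,Y)$ under $\mathbf M$. The other cases show that, given $(v,Y)$, the factorial moment measures of $\eta$ are those of the Poisson process in $\mathbf M_{c_\sigma}$. A Poisson process is determined by these measures, which completes the proof. ∎

## 7. From loops to a fixed time

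### 7.1 Short additional walks

Let $\Psi=\Psi[\ell]$ be tame, and put $\phi(z,y)=G^+(z,y)/r\le C$. Call a random vertex $z$ **remote** if $\max_{y\in\Gamma(u)}\phi(z,y)\to0$ in probability for every $u$. In that case
$$\sum_ye^{b\Psi(y)}\phi(z,y)^\gamma\to0\quad\text{in probability}\qquad(b>\alpha,\ \gamma>0).\tag{18}$$
Indeed, the sites outside $\Gamma(u)$ contribute at most $Ce^{-(b-b_0)u}S_{b_0}(\Psi)$ for $b_0\in(\alpha,b)$. By (R1) and (4), deterministic vertices are remote for regular fields.

Fix $u\in\mathbb R$ and $\delta>0$. Say that an increment $a\ge0$ **disturbs** $y$ if
$$a>\delta\rho\quad\text{and}\quad\max\{\Psi(y),\ \Psi(y)+\sigma a/\rho\}\ge-u.$$
This condition is increasing in $a$. There are $b>\alpha$ and $\gamma\in(0,1]$ such that, for fixed $\Psi$ and $j\le2\varepsilon_0rd$,
$$P^z\big(\ell_j(y)\text{ disturbs }y\big)\le C_{u,\delta}\,e^{b\Psi(y)}\Big(\frac j{rd}+\phi(z,y)\Big)^\gamma.\tag{19}$$
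To see this, note that (5) and Markov's inequality bound the probability by $C_\delta(j/(rd)+\phi(z,y))$. If $\sigma=-1$, the probability vanishes unless $\Psi(y)\ge-u$, so we may take $\gamma=1$. If $\sigma=+1$, then (7) also bounds it by $Ce^{\beta(\Psi(y)+u)}$. Take the weighted geometric mean of the two bounds, with $b\in(\alpha,\beta)$ and $\gamma=1-b/\beta$.

### 7.2 The walk started at $o$

Let $(\mathcal F_j)$ be the filtration of the walk. Fix $\varepsilon\in(0,\varepsilon_0)$ and put $M=\lceil\varepsilon rd\rceil$. Define a measure on pairs $(X,T)$ by
$$\mathbf R_\varepsilon=\frac1{\varepsilon r\deg o}\sum_{j=n}^{n+M-1}P^o\big((X,j)\in\cdot\,,\ X_j=o\big).$$
By (13), its law of $X[0,T]$ dominates $\varepsilon^{-1}\mathbf Q(\text{loop}\in\cdot\,;\,0\le v<\varepsilon)$. The mass of the latter tends to one by Proposition 9.

On $\mathcal F_n$, the density of $\mathbf R_\varepsilon$ with respect to $P^o$ is, by (5),
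$$\vartheta=\frac{E^{X_n}\ell_M(o)}{\varepsilon r}\le1+o(1)+\frac{\phi(X_n,o)}\varepsilon.$$
So $E(\vartheta-1)_+\to0$ by (6), while $\liminf E\vartheta\ge1$. Thus $\vartheta\to1$ in $L^1$. Up to vanishing errors in total variation, we conclude that under $\mathbf R_\varepsilon$:

* $X[0,n]$ is the ordinary walk;
* $X[0,T]$ has the law of the loop under $\mathbf Q(\cdot\mid0\le v<\varepsilon)$.

Let $A\subset(0,\infty)$ be an $\mathcal F_n$-measurable upper half-line. Apply the strong Markov property at the visit to $y$ that first brings the increment of its local time into $A$. By (5), on $\{\vartheta\ge1/2\}$,
$$\mathbf R_\varepsilon\big(\ell_T(y)-\ell_n(y)\in A\mid\mathcal F_n\big)\le C\Big(1+\frac{\phi(o,y)}\varepsilon\Big)P^{X_n}\big(\ell_M(y)\in A\big),\tag{20}$$
with $C$ independent of $\varepsilon$.

By (20) and (7), Lemma 4 applies to the increment $\ell_T-\ell_n$. Since $\Psi[\ell_T]$ is regular, $\Psi:=\Psi[\ell_n]$ is regular under $\mathbf R_\varepsilon$, and hence under $P^o$. In particular, $o$ is remote.

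The endpoint $X_n$ is remote as well. Indeed, by Lemma 4 and (7), $\Psi[\ell_{n-j_N}]$ is tame and comparable with $\Psi$. Its level sets are $\mathcal F_{n-j_N}$-measurable and have tight size. For each of their sites $y$, (6) gives $E[\phi(X_n,y)\mid\mathcal F_{n-j_N}]=o(1)$.

Now combine (18), (19) and (20). On $\{\vartheta\ge1/2\}$, the conditional probability that $\ell_T-\ell_n$ disturbs some site is at most
$$C_{u,\delta}\sum_ye^{b\Psi(y)}\big(2\varepsilon+\phi(X_n,y)\big)^\gamma\Big(1+\frac{\phi(o,y)}\varepsilon\Big)\le C_{u,\delta}(2\varepsilon)^\gamma S_b(\Psi)+o_P(1).$$
The law of $S_b(\Psi)$ under $P^o$ is tight and does not depend on $\varepsilon$. So the probability of any disturbance vanishes as $N\to\infty$ and then $\varepsilon\downarrow0$.

Consider the sums on the left of (9), for Lipschitz $f$ depending on finitely many coordinates. By regularity of $\Psi$ and the last estimate, their values for $\Psi[\ell_n]$ and $\Psi[\ell_T]$ differ by a quantity tending to zero in probability in the same double limit. Also,
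$$|Y[\ell_T](f)-Y[\ell_n](f)|\le2\varepsilon\|f\|_\infty .$$

Proposition 9 identifies the limit for $\ell_T$. Its intensity is (3) multiplied by $e^{\sigma\alpha v}$, with $v$ uniform on $[0,\varepsilon]$. Letting $\varepsilon\downarrow0$, every subsequential limit of $(Y[\ell_n],\Psi[\ell_n])$ has the limit process stated in Theorem 1. Shapes drawn from $\nu_*$ have a unique zero, so Lemma 3(a) proves the theorem for the walk started at $o$.

### 7.3 Arbitrary starting points

In case (W), let $\tau$ be the hitting time of $o$, and let $\ell'$ be the local time of the walk after $\tau$. Since $E^x\tau=d\langle G_o(x,\cdot)\rangle\le Cd$, we have $\tau\le j_N$ with probability tending to one. On this event,
$$\ell'_{n-j_N}\le\ell_n\le\ell'_n+\ell_{\tau\wedge j_N}.\tag{21}$$
Both bounds give tame fields, by Lemma 4 and (7). We check that both fields are close to $\Psi[\ell'_n]$, using $j_N=o(rd)$.

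For the lower bound, the position of the shifted walk at time $n-j_N$ is remote, by the argument used for $X_n$. So (18) and (19) apply.

For the upper bound, $\ell_{\tau\wedge j_N}$ is independent of $\ell'$ and is at most $\ell_{j_N}$. Its starting vertex is deterministic, hence remote. So (18) and (19) apply again.

By (21), $\Psi[\ell_n]$ is therefore tame and close to $\Psi[\ell'_n]$. Moreover, $Y[\ell_n](f)-Y[\ell'_n](f)=O(j_N/(rd))=o(1)$. Lemma 3 completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** The limit process has a unique highest atom, and its shape has a unique zero. Together with (8), this gives uniqueness of $x^*$ and convergence of $(x^*/N,\Psi[\ell_n](x^*))$ to the location and height of that atom. Since $\rho\to\infty$,
$$\sigma\big(\sqrt{2\ell_n(x^*)}-r\big)-m_N=\Psi[\ell_n](x^*)+o_P(1).$$
The stated formula is the law of the highest atom of (3), because $\mathbf H$ and $-\mathbf H$ have the same law. ∎
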